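\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[left=2.5cm,right=2.5cm,top=2.9cm,bottom=2.9cm]{geometry}
\usepackage[colorlinks=true]{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}{Remark}[section]
\numberwithin{equation}{section}
\allowdisplaybreaks

\newcommand{\R}{\mathbb{R}}
\newcommand{\eps}{\varepsilon}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\one}{\mathbf{1}}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\tr}{tr}

\title[Lieb-Oxford inequalities with the Lieb-Narnhofer constant]{Lieb-Oxford inequalities with the Lieb-Narnhofer constant and sharp inequalities for Coulomb screening}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
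We prove that the indirect Coulomb energy of any system of electrons in $\R^3$ is at least $-\frac{9}{10}(\frac{4\pi}{3})^{1/3}\int\rho^{4/3}$. Thus the bound of Lieb and Narnhofer for constant densities holds for every density, with no gradient correction, and the best Lieb-Oxford constant lies between $1.4442$ and $1.4508$. This is the one species case of an inequality for mixtures of charges in every dimension $d\ge3$, for which our constant is optimal. The proof rests on two sharp inequalities. One bounds the energy gained by screening a point charge in an arbitrary background, and the other compares polarization with capacity.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

The subject of this paper is the Lieb-Oxford inequality, which bounds the Coulomb repulsion of a many body system from below in terms of its one body density. It is a basic tool in the theory of the stability of matter \cite{LS}, and its constant is built into the standard approximations of density functional theory \cite{PBE}. It is also the step by which Lundholm, Nam, and Portmann \cite{LNP} and Mallick and Nguyen \cite{MN} pass from interpolation inequalities with a Coulomb term to many body Hardy-Lieb-Thirring inequalities.

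Throughout, $d\ge3$, $\omega_d$ is the volume of the unit ball, and $c_d=d(d-2)\omega_d$. We write
$$
G(x)=|x|^{2-d},\quad G_x=G(\cdot-x),\quad \phi_f=G*f,\quad D(f,g)=\frac12\int_{\R^d}f\phi_g,\quad D(f)=D(f,f),
$$
so that $-\Delta\phi_f=c_df$ and $D(f)=\frac1{2c_d}\int|\nabla\phi_f|^2$. We also set
\begin{equation}\label{const}
q=2-\frac2d,\qquad q'=\frac{2d-2}{d-2},\qquad \Lambda_d=\frac{d^2}{2(d+2)}\,\omega_d^{1-2/d}.
\end{equation}
Let $P$ be a probability measure on $(\R^d)^N$, and let its density $\rho$ be the sum of its $N$ marginals. The inequality reads
\begin{equation}\label{LO}
\int\sum_{1\le i<j\le N}G(x_i-x_j)\,dP\ \ge\ D(\rho)-C\int_{\R^d}\rho^{q},
\end{equation}
with $C$ independent of $N$ and $P$. We denote by $C_{LO}(d)$ the smallest such constant.

For $d=3$, inequality \eqref{LO} is due to Lieb \cite{Lieb}, with $C=8.52$. The constant was lowered to $1.68$ by Lieb and Oxford \cite{LO}, to $1.64$ by Chan and Handy \cite{CH}, and to $1.58$ by Lewin, Lieb, and Seiringer \cite{LLS22}. The last value is the best that we know of. See \cite{Ros} for recent work at fixed $N$. In the other direction, the body-centred cubic crystal gives $C_{LO}(3)\ge1.4442$, see \cite{CP,LLS19}, and it is conjectured that the uniform electron gas gives the exact value \cite{OC,RPCP}.

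Much more is known when the density is constant. The bound of Lieb and Narnhofer \cite{LN} for jellium then gives \eqref{LO} with the constant
$$
\Lambda_3=\frac9{10}\Big(\frac{4\pi}3\Big)^{1/3}=1.45079\ldots
$$
(see \cite{SM} for other dimensions). For a general density, constants close to $\Lambda_3$ have been reached by Benguria, Bley, and Loss \cite{BBL} and by Lewin and Lieb \cite{LL}, but only at the price of an additional term involving derivatives of $\rho$. The central question is therefore whether an inhomogeneous density can do substantially better than a homogeneous one.

\medskip
Our first main result shows that no density violates the Lieb-Narnhofer bound. We state it for several species of particles, since in this form the constant is optimal.

\begin{thm}\label{thm1}
Let $d\ge3$ and $N,K\ge1$. Let $\{1,\dots,N\}$ be the disjoint union of $I_1,\dots,I_K$, let $e_1,\dots,e_K>0$, and set $m_i=e_k$ for $i\in I_k$. Let $P$ be a probability measure on $(\R^d)^N$, and let $\rho_k$ be the sum of its marginals with index in $I_k$. Assume that $\rho_k\in L^q(\R^d)$ for every $k$, and set $\rho=\sum_ke_k\rho_k$. Then
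\begin{equation}\label{main}
\int\sum_{1\le i<j\le N}m_im_jG(x_i-x_j)\,dP\ \ge\ D(\rho)-\Lambda_d\,\|\rho\|_{L^q}^{1-2/d}\sum_{k=1}^Ke_k^{1+2/d}\|\rho_k\|_{L^q}.
\end{equation}
The constant $\Lambda_d$ is optimal, already for $K=2$.
\end{thm}

Here $D(\rho)$ is finite by the Hardy-Littlewood-Sobolev inequality, since $1<\frac{2d}{d+2}<q$. Taking $K=1$ and using the lower bound of \cite{CP,LLS19}, we obtain

\begin{cor}\label{cor1}
Inequality \eqref{LO} holds with $C=\Lambda_d$ for every $d\ge3$. In particular,
$$
1.4442\le C_{LO}(3)\le1.4508 .
$$
\end{cor}

\begin{remark}
Corollary \ref{cor1} proves the conjecture of \cite{OC,RPCP} up to a factor smaller than $1.005$. It does not prove the conjecture itself, and we do not claim that $\Lambda_d$ is optimal for $K=1$. Any smaller constant in \eqref{LO} would improve the Lieb-Narnhofer bound for the uniform gas.
\end{remark}

\begin{remark}
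One may take $dP=|\psi|^p\,dX$ for any normalized $\psi\in L^p(\R^{dN})$. Hence the Lieb-Oxford inequality in \cite[Section 4]{MN}, whose constant comes from the maximal theorem, holds with $\Lambda_d$ for the exponent $d-2$. Other Riesz exponents are not treated here. An inequality for unequal charges, of a different form, can be found in \cite[Chapter 6]{LS}.
\end{remark}

We deduce Theorem \ref{thm1} from a one body inequality. For $0\le\rho\in L^1\cap L^q$, $x\in\R^d$, and $m>0$, define
\begin{equation}\label{defw}
w_\rho(x,m)=\sup\big\{m\phi_\mu(x)-D(\mu):\ 0\le\mu\le\rho\big\}.
\end{equation}
This is the binding energy of a point charge $m$, placed at $x$, with a fluid of the opposite sign whose density may not exceed $\rho$. When $\rho$ is constant, the fluid fills a ball and the binding energy is $\Lambda_dm^{1+2/d}\rho^{1-2/d}$. Our second main result says that, in the $L^{q'}$ norm, this local formula is an upper bound for every $\rho$.

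\begin{thm}\label{thm2}
Let $d\ge3$, $m>0$, and $0\le\rho\in L^1(\R^d)\cap L^q(\R^d)$. Then
\begin{equation}\label{screen}
\|w_\rho(\cdot,m)\|_{L^{q'}}\le\Lambda_d\,m^{1+2/d}\,\|\rho\|_{L^q}^{1-2/d},
\end{equation}
and the constant $\Lambda_d$ is optimal.
\end{thm}

The geometric input of Theorem \ref{thm2} is our third result. Let $\dot H^1$ be the completion of $C_c^\infty(\R^d)$ for the norm $\|\nabla\eta\|_{L^2}$. For a bounded, compactly supported $V\ge0$ and a function $f$ bounded on its support, put
\begin{equation}\label{defQ}
\cQ_V(f)=\frac1{c_d}\inf_{\eta\in\dot H^1}\int_{\R^d}\Big(|\nabla\eta|^2+V(f-\eta)^2\Big).
\end{equation}
One may view $V$ as an imperfect conductor. Then $\cQ_V(1)$ is its capacity, and the numbers $\cQ_V(y_i)$, where $y_1,\dots,y_d$ are the coordinate functions, measure its polarization.

\begin{thm}\label{thm3}
Let $d\ge3$ and let $V\in L^\infty(\R^d)$ be non-negative with compact support. Then
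\begin{equation}\label{pol}
\sum_{i=1}^d\cQ_V(y_i)\ \ge\ \frac d{d-2}\,\cQ_V(1)^{\frac d{d-2}}.
\end{equation}
\end{thm}

\begin{remark}
Taking $V=k\one_E$ and letting $k\to\infty$ gives the same inequality for a smooth perfect conductor $E$, with equality for balls. Comparisons of polarization with capacity go back to Schiffer and Szeg\H{o} \cite{SS}; we do not know whether this limiting case has been proved before. The planar analogue is the Suita conjecture, proved by B{\l}ocki \cite{Bl}.
\end{remark}

Let us compare our method with earlier ones. The proofs in \cite{LO,CH,LLS22} follow Onsager \cite{On} and smear each particle into a radial cloud, whose size is determined by the value of $\rho$ at the particle. The proofs in \cite{LNP,MN}, like that in \cite{Lieb}, use a maximal function. In both cases there is a loss wherever $\rho$ varies.

We also use Onsager's argument, but our cloud is the optimizer of \eqref{defw}, which in general is not radial. Such clouds are known in potential theory as partial balayages \cite{GS}. They were used for Coulomb gases by Lieb, Rougerie, and Yngvason \cite{LRY}, and they are close in spirit to the cells of the model in \cite{SPK}. The new point is that the screening energy, as a function of the position \emph{and of the charge}, satisfies
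\begin{equation}\label{pde-intro}
\Delta_xw+c_d\,m\rho\ \ge\ d(d-2)\,m^2\,(\partial_m^2w)^{\frac d{d-2}},
\end{equation}
with equality when $\rho$ is constant. Indeed, the second derivatives of $w$ in $m$ and in $x$ describe the response of the cloud to a point charge and to a point dipole. After a Kelvin transform they become a capacity and a polarization, and \eqref{pde-intro} becomes \eqref{pol}. Inequality \eqref{pde-intro} is of hyperbolic type, with $m$ as the time variable, and an energy estimate yields \eqref{screen} with no loss. We prove \eqref{pde-intro} for a smooth approximation of $w$, so that no free boundary regularity is needed.

Theorem \ref{thm3} follows from a pointwise identity. It combines the quadratic null Lagrangian of the translation method \cite{Ta} with weights that depend on the capacitary potential. The use of such weights is suggested by the proofs of the Suita conjecture in \cite{Bl,BL}.

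\medskip
Theorems \ref{thm3}, \ref{thm2}, and \ref{thm1} are proved in Sections \ref{sect-pol}, \ref{sect-screen}, and \ref{sect-LO}, in this order. Appendix \ref{sect-app} contains the computation of the derivatives of the regularized screening energy.

\section{Polarization and capacity - Proof of Theorem \ref{thm3}}\label{sect-pol}

We first introduce two quadratic forms and four weights. They are then assembled into a sum of squares which differs from the energy density by a divergence.

\subsection{Preliminaries}

For real $d\times d$ matrices, let $M:M'=\tr(M^TM')$, $|M|^2=M:M$, and
$$
\cN(M,M')=\tr(MM')-\tr M\,\tr M'.
$$
Define
$$
\cA_+(M)=|M|^2+\frac{\cN(M,M)}{d-1},\qquad \cA_-(M)=|M|^2-\cN(M,M).
$$
Write $M=S+A+tI$, with $S$ symmetric and trace free and $A$ antisymmetric. Then $\cN(M,M)=|S|^2-|A|^2-d(d-1)t^2$, and therefore
\begin{equation}\label{Apos}
\cA_+(M)=\frac d{d-1}|S|^2+\frac{d-2}{d-1}|A|^2\ge0,\qquad \cA_-(M)=2|A|^2+d^2t^2\ge0 .
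\end{equation}

\begin{lem}\label{lem-weights}
For $0<z<1$, set
$$
\lambda=\frac{d\,z^d}{1-z^d},\qquad \kappa=\frac{2z^{2d-2}}{(1-z^d)^2}\int_z^1s^{1-d}(1-s^d)\,ds,\qquad b=\lambda+d\kappa,\qquad c=\frac{1-d\kappa}{d-1}.
$$
Then $0<\kappa\le1/d$, and $\kappa=O(z^d)$ as $z\to0$. Moreover,
\begin{gather}
zc'=\frac{2(1-\kappa)\lambda}{d-1}-2\kappa(\lambda+d),\qquad zb'-(d-2)b=(1-\kappa)\lambda^2+\kappa(\lambda+d)^2,\label{odes}\\
b\,(1-z^{d-2})\le(d-2)z^{d-2}.\label{bbound}
\end{gather}
\end{lem}

\begin{proof}
For $s\ge z$ we have $z^{2d-2}s^{1-d}\le s^{d-1}$, and $\int_z^1s^{d-1}(1-s^d)\,ds=(1-z^d)^2/(2d)$. Hence $\kappa\le1/d$. The behaviour at $0$ follows from $\int_z^1s^{1-d}\,ds\le z^{2-d}$. Differentiating the definitions gives
$$
z\lambda'=\lambda(\lambda+d),\qquad z\kappa'=2(\lambda+d-1)\kappa-\frac{2\lambda}d .
$$
Consequently,
$$
zc'=\frac{2\lambda-2d(\lambda+d-1)\kappa}{d-1},\qquad zb'-(d-2)b=\lambda^2+2d\kappa\lambda+d^2\kappa,
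$$
which is \eqref{odes}. The last expression equals $b^2+d^2\kappa(1-\kappa)\ge b^2$, so
$$
\Big(\frac{z^{d-2}}b\Big)'=-z^{d-3}\,\frac{zb'-(d-2)b}{b^2}\le-z^{d-3}.
$$
Integrating over $(z,1)$ and using $b>0$, we get \eqref{bbound}.
\end{proof}

\subsection{Proof of Theorem \ref{thm3}}

We may assume that $V\not\equiv0$. Let $U$ be the minimizer in the definition of $\cQ_V(1)$. By truncation $0\le U\le1$, and
$$
-\Delta U=V(1-U),\qquad \cQ_V(1)=\frac1{c_d}\int V(1-U)=:a^{d-2}.
$$
Thus $U=c_d^{-1}G*(V(1-U))$ belongs to $C^1\cap W^{2,2}_{loc}$, and $0<U<1$ by the strong maximum principle. Set
$$
z=U^{\frac1{d-2}}\qquad\text{and}\qquad\nu=\frac{\nabla z}z=\frac{\nabla U}{(d-2)U}.
$$
Then
\begin{equation}\label{divnu}
\dv\nu=-(d-2)|\nu|^2-\frac{1-z^{d-2}}{(d-2)z^{d-2}}\,V,
\end{equation}
and, as $|y|\to\infty$,
\begin{equation}\label{asym}
z(y)=\frac a{|y|}\big(1+O(|y|^{-1})\big),\qquad y\cdot\nu(y)=-1+O(|y|^{-1}).
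\end{equation}
From now on, $\lambda,\kappa,b,c$ and their derivatives are evaluated at $z(y)$.

Let $\eta\in C_c^\infty(\R^d;\R^d)$ and $X(y)=y-\eta(y)$. By density, it is enough to prove that
\begin{equation}\label{goal}
\int|\nabla\eta|^2+\int V|X|^2\ \ge\ d^2\omega_d\,a^d ,
\end{equation}
because $d^2\omega_d/c_d=d/(d-2)$. Define
$$
M_{ik}=\partial_kX_i,\qquad R_{ik}=X_i\nu_k,\qquad Z=(X\cdot\nabla)X-X\dv X .
$$
One has
$$
\dv Z=\cN(M,M),\qquad \nu\cdot Z=\cN(M,R),\qquad \nu\cdot\nabla|X|^2=2M:R,\qquad \cN(R,R)=0 .
$$
Consider
$$
\Sigma=(1-\kappa)\,\cA_+(M+\lambda R)+\kappa\,\cA_-\big(M+(\lambda+d)R\big),
$$
which is non-negative by \eqref{Apos}. Expanding and using \eqref{odes}, we find
$$
\Sigma=|M|^2+c\,\cN(M,M)+2b\,M:R+zc'\,\cN(M,R)+\big(zb'-(d-2)b\big)|X|^2|\nu|^2 .
$$
Since $\nabla b=zb'\nu$ and $\nabla c=zc'\nu$, it follows from \eqref{divnu} and \eqref{bbound} that
\begin{equation}\label{calib}
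|M|^2+V|X|^2+\dv\big(b|X|^2\nu+cZ\big)=\Sigma+\Big(1-\frac{b\,(1-z^{d-2})}{(d-2)z^{d-2}}\Big)V|X|^2\ \ge\ 0 .
\end{equation}

We integrate \eqref{calib} over a ball $B_L$ containing the supports of $\eta$ and $V$. Since $\int\dv\eta=0$,
$$
\int_{B_L}|M|^2=d|B_L|+\int|\nabla\eta|^2=L\,|\partial B_L|+\int|\nabla\eta|^2 .
$$
On $\partial B_L$ we have $X=y$ and $cZ=-(1-d\kappa)y$, so the outward flux density is $L(b\,y\cdot\nu-1+d\kappa)$. Using $d\kappa=b-\lambda$, we obtain
$$
\int|\nabla\eta|^2+\int V|X|^2\ \ge\ L\int_{\partial B_L}\big(\lambda-b\,(1+y\cdot\nu)\big).
$$
By \eqref{asym} and Lemma \ref{lem-weights}, the integrand on the right is $d\,a^dL^{-d}+O(L^{-d-1})$. Letting $L\to\infty$ gives \eqref{goal}. \qed

\section{The screening energy - Proof of Theorem \ref{thm2}}\label{sect-screen}

In the first subsection we regularize \eqref{defw}. The differential inequality is derived in the second subsection and integrated in the third.

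\subsection{Preliminaries}\label{sect-prel}

Fix $0\le\rho\in C_c^\infty(\R^d)$ and $\eps>0$. Choose a smooth convex function $j:\R\to\R$ with $j=0$ on $(-\infty,0]$ and $j'=1$ on $[\eps,\infty)$. Then
\begin{equation}\label{j}
0\le j'\le1\qquad\text{and}\qquad \max\{t-\eps,0\}\le j(t)\le t\,j'(t).
\end{equation}
For $x\in\R^d$ and $m>0$, define
\begin{equation}\label{defW}
W(x,m)=\min_{\psi\in\dot H^1}\Big\{\frac1{2c_d}\int|\nabla\psi|^2+\int\rho\,j(mG_x-\psi)\Big\}.
\end{equation}
The functional is continuous, coercive, and strictly convex, so it has a unique minimizer $\psi=\psi_{x,m}$. We attach to $(x,m)$ the functions
$$
h=mG_x-\psi,\qquad \mu=\rho\,j'(h),\qquad V=c_d\,\rho\,j''(h).
$$

\begin{lem}\label{lem-basic}
We have $\psi=\phi_\mu$, $0\le\mu\le\rho$, $h\ge0$, and $\int\mu\le m$. Moreover,
\begin{equation}\label{sandwich}
0\le W(x,m)\le w_\rho(x,m)\le D(\mu)+\int\rho h\le W(x,m)+\eps\|\rho\|_{L^1}.
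\end{equation}
\end{lem}

\begin{proof}
The Euler-Lagrange equation is $-\Delta\psi=c_d\mu$, so $\psi=\phi_\mu$. The function $h$ is continuous away from $x$, tends to $+\infty$ at $x$ and to $0$ at infinity, and is harmonic in $\{h<0\}$. By the maximum principle this set is empty. Multiplying $h(y)\ge0$ by $|y|^{d-2}$ and letting $|y|\to\infty$ gives $\int\mu\le m$.

Next, $W=D(\mu)+\int\rho\,j(h)$. By \eqref{j}, this gives the first and the last inequality in \eqref{sandwich}, and also
$$
W\le D(\mu)+\int\mu h=m\phi_\mu(x)-D(\mu)\le w_\rho(x,m).
$$
Finally, if $0\le\tilde\mu\le\rho$, then $D(\tilde\mu-\mu)\ge0$ and $h\ge0$ imply
$$
m\phi_{\tilde\mu}(x)-D(\tilde\mu)\le D(\mu)+\int\tilde\mu h\le D(\mu)+\int\rho h.\qedhere
$$
\end{proof}

The next lemma is proved in Appendix \ref{sect-app}. Subscripts $m$ denote derivatives, while $\nabla$ and $\Delta$ act on $W$ in the variable $x$.

\begin{lem}\label{lem-deriv}
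The function $W$ is smooth on $\R^d\times(0,\infty)$. For each $(x,m)$, the potential $V$ is bounded and has compact support in $\R^d\setminus\{x\}$, and
\begin{gather}
W_m=\phi_\mu(x),\qquad \nabla W=m\,(\nabla\phi_\mu)(x),\label{first}\\
W_{mm}=\cQ_V(G_x),\qquad \Delta W=-c_d\,m\rho(x)+m^2\sum_{i=1}^d\cQ_V(\partial_{x_i}G_x).\label{second}
\end{gather}
\end{lem}

\subsection{The differential inequality}

In the rest of this section we write
$$
n=\frac d{d-2}\qquad\text{and}\qquad\beta=\frac2d .
$$
Note that $n(1-\beta)=1$, $q'=n+1$, and $q=1+1/n$.

\begin{lem}\label{lem-pde}
On $\R^d\times(0,\infty)$, we have $W_{mm}\ge0$ and
\begin{equation}\label{pde}
d(d-2)\,m\,\big(m\,W_{mm}^{\,n}-\omega_d\rho\big)\le\Delta W .
\end{equation}
\end{lem}

\begin{proof}
Fix $(x,m)$. The Kelvin transform $\tilde f(y)=|y|^{2-d}f(x+y/|y|^2)$ is an isometry of $\dot H^1$ onto itself. Put $\tilde V(y)=|y|^{-4}V(x+y/|y|^2)$. This potential is bounded and compactly supported, by Lemma \ref{lem-deriv}. A change of variables gives $\int Vf^2=\int\tilde V\tilde f^2$, and hence $\cQ_V(f)=\cQ_{\tilde V}(\tilde f)$. The transforms of $G_x$ and of $\partial_{x_i}G_x$ are $1$ and $(d-2)y_i$. Theorem \ref{thm3}, applied to $\tilde V$, therefore gives
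$$
\sum_{i=1}^d\cQ_V(\partial_{x_i}G_x)\ge d(d-2)\,\cQ_V(G_x)^n .
$$
Inserting this in \eqref{second} yields \eqref{pde}.
\end{proof}

\subsection{Proof of Theorem \ref{thm2}}

Since $w_\rho(x,m)=m^2w_{\rho/m}(x,1)$, it suffices to prove \eqref{screen} for $m=1$. In Steps 1 to 3 we assume that $\rho\in C_c^\infty(\R^d)$, and $C$ denotes constants depending only on $d$ and $\rho$.

\medskip
\noindent\textit{Step 1: Integration in $x$.} The function $\mu$ is bounded by $\rho$ and has mass at most $m$. For $x$ in a bounded set we split the integrals defining $\phi_\mu(x)$ and $\nabla\phi_\mu(x)$ at distance $m^{1/d}$ from $x$. For large $x$ we use the compact support of $\rho$. By \eqref{first}, this gives, for $0<m\le1$,
\begin{equation}\label{bounds}
0\le W_m\le Cm^{2/d}(1+|x|)^{2-d},\qquad |\nabla W|\le Cm^{1+1/d}(1+|x|)^{1-d}.
\end{equation}
Let $L\ge1$ and $I(m)=\int_{B_L}|\nabla W(x,m)|^2\,dx$. Then $I(m)\le Cm^{2+\beta}$, and Green's formula shows that
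$$
\int_{B_L}W_m\Delta W\,dx\le-\frac12I'(m)+Cm^{1+3/d}L^{2-d}.
$$
The weight $(1-m)/m^2$ is non-negative and decreasing on $(0,1]$ and vanishes at $1$. An integration by parts in $m$ thus gives, for $0<\delta<1$,
\begin{equation}\label{step1}
\int_\delta^1\frac{1-m}{m^2}\int_{B_L}W_m\Delta W\,dx\,dm\le\frac{I(\delta)}{2\delta^2}+CL^{2-d}\le C\delta^\beta+CL^{2-d}.
\end{equation}

\medskip
\noindent\textit{Step 2: Integration in $m$.} Set
$$
Y=\beta m^{-\beta}W_m,\qquad T=m^{1-\beta}W_{mm},\qquad r=\omega_d\rho,\qquad p(m)=(1-m)m^{\beta-1}.
$$
Then $0\le Y\le C$ by \eqref{bounds}, $T\ge0$, $T=Y+mY_m/\beta$, and $T^n=mW_{mm}^{\,n}$. Multiply \eqref{pde} by $\beta(1-m)m^{-2}W_m=p\,Y/m$ and use \eqref{step1}. We get
\begin{equation}\label{step2a}
\int_{B_L}\int_\delta^1p\,Y\,(T^n-r)\,dm\,dx\le C\delta^\beta+CL^{2-d}.
\end{equation}
By convexity, $T^n\ge Y^n+nY^{n-1}(T-Y)$, so that
$$
YT^n\ge Y^{n+1}+\frac{n}{(n+1)\beta}\,m\,\partial_m(Y^{n+1}).
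$$
The function $mp(m)$ vanishes at $1$ and has derivative $\beta p-m^\beta$. Integrating by parts, we obtain, for each $x$,
\begin{equation}\label{step2b}
\int_\delta^1p\,YT^n\,dm\ge\frac1{n+1}\int_\delta^1\Big(p+\frac n\beta\,m^\beta\Big)Y^{n+1}\,dm-C\delta^\beta .
\end{equation}
On the other hand, by Young's inequality,
\begin{equation}\label{step2c}
rY\le\frac{Y^{n+1}}{n+1}+\frac n{n+1}\,r^q .
\end{equation}
When \eqref{step2b} and \eqref{step2c} are inserted in \eqref{step2a}, the terms containing $pY^{n+1}$ cancel. We let $\delta\to0$ and then $L\to\infty$. Since $\int_0^1p\,dm=1/(\beta(\beta+1))$, the result is
\begin{equation}\label{step2}
\int_{\R^d}\int_0^1Y^{n+1}\,(\beta+1)m^\beta\,dm\,dx\le\int_{\R^d}r^q\,dx .
\end{equation}

\medskip
\noindent\textit{Step 3: Conclusion for smooth $\rho$.} Taking $\psi=0$ in \eqref{defW} shows that $0\le W(x,m)\le m\phi_\rho(x)$. Hence
$$
W(x,1)=\int_0^1W_m\,dm=\frac1{\beta(\beta+1)}\int_0^1Y\,(\beta+1)m^\beta\,dm .
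$$
The measure $(\beta+1)m^\beta\,dm$ is a probability on $(0,1)$. By Jensen's inequality and \eqref{step2},
$$
\|W(\cdot,1)\|_{L^{n+1}}\le\frac1{\beta(\beta+1)}\Big(\int r^q\Big)^{\frac1{n+1}}=\Lambda_d\|\rho\|_{L^q}^{1-2/d}.
$$
By \eqref{sandwich}, $W(\cdot,1)\to w_\rho(\cdot,1)$ pointwise as $\eps\to0$. Fatou's lemma now gives \eqref{screen}.

\medskip
\noindent\textit{Step 4: General $\rho$.} The function $w_\rho(\cdot,1)$ is a supremum of lower semicontinuous functions, so it is measurable. Take $0\le f_\ell\in C_c^\infty$ converging to $\rho$ in $L^q$ and almost everywhere. If $0\le\mu\le\rho$, then $\mu_\ell=\min\{\mu,f_\ell\}$ is admissible for $w_{f_\ell}$. It satisfies $D(\mu_\ell)\le D(\mu)$ and $\liminf\phi_{\mu_\ell}(x)\ge\phi_\mu(x)$. Therefore $w_\rho\le\liminf w_{f_\ell}$ everywhere, and \eqref{screen} follows from Step 3 and Fatou's lemma.

\medskip
\noindent\textit{Step 5: Optimality.} Let $B$ be the ball of radius $R$ centred at $0$, and let $e=\omega_dR^d$ be its volume. In $B$ one has $\phi_{\one_B}(y)=eR^{2-d}\big(\frac d2-\frac{d-2}2|y|^2R^{-2}\big)$, which gives
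\begin{equation}\label{ball}
e\,\phi_{\one_B}(0)-D(\one_B)=\Big(\frac d2-\frac d{d+2}\Big)e^2R^{2-d}=\Lambda_d\,e^{1+2/d}.
\end{equation}
Take $e=1$ and $\rho=\one_{B_L}$. Then $w_\rho(x,1)\ge\Lambda_d$ for $|x|<L-R$. As $L\to\infty$, the ratio of the two sides of \eqref{screen} tends to $1$. \qed

\section{Lieb-Oxford inequalities - Proof of Theorem \ref{thm1}}\label{sect-LO}

\subsection{Proof of the inequality}

We start from Onsager's argument, applied to the clouds of Section \ref{sect-prel}.

\begin{lem}\label{lem-Onsager}
Let $0\le f\in C_c^\infty(\R^d)$, $x_1,\dots,x_N\in\R^d$, and $m_1,\dots,m_N>0$. Then
$$
\sum_{i<j}m_im_jG(x_i-x_j)\ge\sum_{i=1}^N\big(m_i\phi_f(x_i)-w_f(x_i,m_i)\big)-D(f).
$$
\end{lem}

\begin{proof}
Let $\mu_i$ and $h_i=m_iG_{x_i}-\phi_{\mu_i}$ be given by Lemma \ref{lem-basic}, for the background $f$ and the point $(x_i,m_i)$. Since $h_i,h_j,\mu_i\ge0$,
$$
m_im_jG(x_i-x_j)\ge m_j\phi_{\mu_i}(x_j)=\int m_jG_{x_j}\,\mu_i\ge\int\phi_{\mu_j}\,\mu_i=2D(\mu_i,\mu_j).
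$$
We sum over $i<j$ and use $D(\sum_i\mu_i-f)\ge0$. This yields
$$
\sum_{i<j}m_im_jG(x_i-x_j)\ge D\Big(\sum_i\mu_i\Big)-\sum_iD(\mu_i)\ge\sum_i\Big(\int f\phi_{\mu_i}-D(\mu_i)\Big)-D(f).
$$
By \eqref{sandwich},
$$
\int f\phi_{\mu_i}-D(\mu_i)=m_i\phi_f(x_i)-\int fh_i-D(\mu_i)\ge m_i\phi_f(x_i)-w_f(x_i,m_i)-\eps\|f\|_{L^1}.
$$
It remains to let $\eps\to0$.
\end{proof}

Integrate Lemma \ref{lem-Onsager} with respect to $P$, and apply H\"older's inequality and Theorem \ref{thm2}. We obtain
\begin{align*}
\int\sum_{i<j}m_im_jG(x_i-x_j)\,dP&\ge2D(\rho,f)-D(f)-\sum_{k=1}^K\int\rho_k(x)\,w_f(x,e_k)\,dx\\
&\ge2D(\rho,f)-D(f)-\Lambda_d\|f\|_{L^q}^{1-2/d}\sum_{k=1}^Ke_k^{1+2/d}\|\rho_k\|_{L^q}.
\end{align*}
Now let $f\to\rho$ in $L^1\cap L^q$. By the Hardy-Littlewood-Sobolev inequality, $2D(\rho,f)-D(f)\to D(\rho)$, and \eqref{main} follows.

\subsection{Optimality of the constant}

We use a randomly translated crystal immersed in a fluid of very small charges. The idea of surrounding a floating crystal by a fluid comes from \cite{LLS19}.

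Let $B$ be the ball of radius $1/2$ centred at $0$, and let $e_1=|B|$. Given an integer $L\ge3$, set $\Omega=[0,L+2]^d$, and choose $\tau$ uniformly in $[0,1]^d$. The first species consists of $L^d$ particles of charge $e_1$, placed at the points $a+\tau$ with $a\in\{1,\dots,L\}^d$. The balls $a+\tau+B$ are disjoint and contained in $\Omega$. Let $F_\tau$ be the complement of their union in $\Omega$; its volume $v$ does not depend on $\tau$. The second species consists of $M$ particles of charge $e_2=v/M$ which, given $\tau$, are independent and uniformly distributed in $F_\tau$. We write $\mathbb E$ for the expectation.

We first evaluate the last term in \eqref{main}. One has $\rho_1=\one_{[1,L+1]^d}$ and $e_2\rho_2=\mathbb E\,\one_{F_\tau}\le\one_\Omega$. Moreover $e_2\rho_2=1-e_1$ on $[2,L]^d$. Thus $\rho$ is independent of $M$, equals $1$ on $[2,L]^d$, and is at most $(1+e_1)\one_\Omega$. Since $e_2^{1+2/d}\|\rho_2\|_{L^q}\le e_2^{2/d}|\Omega|^{1/q}$, we get
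\begin{equation}\label{opt1}
\lim_{L\to\infty}\lim_{M\to\infty}L^{-d}\,\|\rho\|_{L^q}^{1-2/d}\sum_{k=1}^2e_k^{1+2/d}\|\rho_k\|_{L^q}=e_1^{1+2/d}.
\end{equation}

We next estimate the energy. Given $\tau$, the mean repulsion among the particles of the second species is $(1-1/M)D(\one_{F_\tau})$. In the other terms, Newton's theorem allows us to replace the charge at $a+\tau$ by $\one_{a+\tau+B}$. Hence
\begin{equation}\label{opt2}
\mathbb E\sum_{i<j}m_im_jG(x_i-x_j)\le D(\one_\Omega)-L^dD(\one_B).
\end{equation}
Again by Newton's theorem, $e_1G-\phi_{\one_B}$ vanishes outside $B$, and its integral is $e_1\phi_{\one_B}(0)-2D(\one_B)$. It follows that
$$
2D(\rho,\one_\Omega)=\int_\Omega\phi_\rho=2D(\one_\Omega)+L^d\big(e_1\phi_{\one_B}(0)-2D(\one_B)\big).
$$
We combine this with $D(\rho)\ge2D(\rho,\one_\Omega)-D(\one_\Omega)$, \eqref{opt2}, and \eqref{ball}, and find
$$
\mathbb E\sum_{i<j}m_im_jG(x_i-x_j)-D(\rho)\le-L^d\big(e_1\phi_{\one_B}(0)-D(\one_B)\big)=-\Lambda_d\,e_1^{1+2/d}L^d .
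$$
In view of \eqref{opt1}, inequality \eqref{main} fails with any constant smaller than $\Lambda_d$. This finishes the proof of Theorem \ref{thm1}. \qed

\appendix

\section{Proof of Lemma \ref{lem-deriv}}\label{sect-app}

We first remove the singularity of $G$. Put $k(t)=j(t)-t$, which is constant for $t\ge\eps$, and $A=\|\phi_\rho\|_{L^\infty}+1$. By Lemma \ref{lem-basic}, every minimizer satisfies $\|\psi_{x,m}\|_{L^\infty}<A$. Fix $m_0>0$ and choose $r>0$ with $m_0r^{2-d}>A+\eps$. Let $\hat G$ be a smooth function which equals $G$ outside $B_{r/2}$ and is at least $r^{2-d}$ in $B_r$. Suppose that $m>m_0$ and $\|\psi\|_{L^\infty}<A$. Then both $mG_x-\psi$ and $m\hat G_x-\psi$ exceed $\eps$ in $B_r(x)$. We may therefore replace $G$ by $\hat G$ in the argument of $k$, $j'$, and $j''$. In particular, $V$ and $\mu-\rho=\rho\,k'(h)$ vanish in $B_r(x)$.

Let $C_0$ be the space of continuous functions on $\R^d$ vanishing at infinity. The map
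$$
(x,m,\psi)\longmapsto\psi-G*\big(\rho\,j'(m\hat G_x-\psi)\big)\in C_0
$$
is smooth on $\{m>m_0,\ \psi\in C_0,\ \|\psi\|_{L^\infty}<A\}$. Its zeros solve the Euler-Lagrange equation of \eqref{defW}, so by convexity they are exactly the minimizers. At such a zero, the derivative with respect to $\psi$ is $\eta\mapsto\eta+c_d^{-1}G*(V\eta)$, a compact perturbation of the identity. An element of its kernel lies in $\dot H^1$ and solves $-\Delta\eta+V\eta=0$, so it vanishes because $V\ge0$. By the implicit function theorem, $(x,m)\mapsto\psi_{x,m}$ is smooth with values in $C_0$. Since $\psi=G*(\rho\,j'(m\hat G_x-\psi))$, it is also smooth with values in $\dot H^1$. Consequently
$$
W(x,m)=\frac1{2c_d}\int|\nabla\psi|^2+m\phi_\rho(x)-\int\rho\psi+\int\rho\,k(m\hat G_x-\psi)
$$
is smooth.

Let $\partial$ be one of $\partial_m,\partial_{x_1},\dots,\partial_{x_d}$, and set $f=\partial(m\hat G_x)$ and $\eta=\partial\psi_{x,m}$. When $W$ is differentiated, the terms containing $\eta$ cancel by the Euler-Lagrange equation. Thus
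\begin{equation}\label{app1}
\partial W=\partial\big(m\phi_\rho(x)\big)+\int(\mu-\rho)f .
\end{equation}
As $\hat G_x=G_x$ on the support of $\mu-\rho$, this is \eqref{first}.

Next, $c_d\,\partial\mu=V(f-\eta)$, so $-\Delta\eta=V(f-\eta)$. Hence $\eta$ is the minimizer in \eqref{defQ}, and
$$
\int(\partial\mu)f=\frac1{c_d}\int\Big(V(f-\eta)^2+|\nabla\eta|^2\Big)=\cQ_V(f).
$$
Differentiating \eqref{app1} once more gives
$$
\partial^2W=\partial^2\big(m\phi_\rho(x)\big)+\int(\mu-\rho)\,\partial^2(m\hat G_x)+\cQ_V(f).
$$
For $\partial=\partial_m$, the first two terms vanish, and $f=G_x$ on the support of $V$. For $\partial=\partial_{x_i}$, we sum over $i$. Then $\Delta\phi_\rho=-c_d\rho$, $\Delta_x\hat G_x=0$ on the support of $\mu-\rho$, and $f=m\,\partial_{x_i}G_x$ on the support of $V$. This proves \eqref{second} for $m>m_0$, and $m_0>0$ was arbitrary. \qed

\end{document}
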